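\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bP{\mathbb P}
\def\bF{\mathbb F}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\la{\lambda}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\Om{\Omega}
\def\eset{\emptyset}
\def\vir{\textnormal{vir}}
\def\ch{\textnormal{ch}}
\def\GW{\textnormal{GW}}
\def\Hom{\textnormal{Hom}}
\def\Ext{\textnormal{Ext}}
\def\lr#1{\langle#1\rangle}

\begin{document}

\title{Gopakumar-Vafa Invariants and the Bekenstein-Hawking Bound}
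\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Gopakumar-Vafa invariants of a Calabi-Yau threefold are expected to count the microstates of five-dimensional black holes. On this basis, Katz, Klemm, and Vafa predicted that certain sums of the degree-$d$ invariants over all genera grow like $\exp(c\,d^{3/2})$. We prove an upper bound of this order for the quintic threefold and for every other Calabi-Yau complete intersection in a product of projective spaces. The matching lower bound remains open. The invariants themselves are much larger: we deduce that the largest degree-$d$ invariant of the quintic is $\varphi^{d^2/5+o(d^2)}$ when $5|d$, where $\varphi$ is the golden ratio. The exponent $3/2$ comes from a Diophantine estimate for the localization weights of stable pairs on toric threefolds.
\end{abstract}

\tableofcontents

\section{Introduction}

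\subsection{Background and Motivation}

Let $X$ be a smooth projective Calabi-Yau threefold. Its genus-$g$ Gromov-Witten invariant $\GW_{g,\be}$ receives contributions from curves of every genus up to~$g$. In~\cite{Z1}, Zinger splits off the contribution of rational curves in genus one; the resulting reduced invariants led to the genus-one mirror formula for the quintic~\cite{Z2}. He also proposes such a splitting in every genus, governed by the degenerate contributions computed in~\cite{P}. Removing these contributions and the multiple covers gives the \textsf{Gopakumar-Vafa invariants} $n_{g,\be}$ of~\cite{GV}, defined by
\begin{equation}\label{gv_e}
\sum_{\be\neq0}\sum_{g\ge0}\GW_{g,\be}\,u^{2g-2}v^\be
=\sum_{\be\neq0}\sum_{g\ge0}\sum_{r\ge1}\frac{n_{g,\be}}{r}\big(2\sin(ru/2)\big)^{2g-2}v^{r\be}.
\end{equation}
They are integers~\cite{IP} and vanish for $g$ large relative to~$\be$~\cite{DIW}.

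For the quintic threefold, much is now known about one genus at a time; see \cite{CGL,GJR,CGYZ}. At the other extreme, Liu and Ruan \cite[Theorems 1.1,1.2]{LiuR} show that
\begin{equation}\label{cast_e}
n_{g,d}=0~~\hbox{if}~~g>\frac{d^2+5d+10}{10},\qquad
n_{g,d}\neq0~~\hbox{if}~~g=\frac{d^2+5d+10}{10},~~5|d,~~d\ge10.
\end{equation}
The physical meaning of the invariants, however, involves all genera at once. According to Katz, Klemm, and Vafa~\cite{KKV}, the \textsf{BPS index}
\begin{equation}\label{omega_e}
\Om(\be,m)=\sum_{g\ge0}\binom{2g+2}{g+1+m}n_{g,\be},\qquad m\in\Z,
\end{equation}
counts the states of a five-dimensional black hole of charge~$\be$ and spin~$m/2$. If the Picard group of $X$ is generated by an ample class~$H$, the Bekenstein-Hawking formula then predicts that
\begin{equation}\label{kkv_e}
\log\big|\Om(d,0)\big|\sim\frac{4\pi}{3\sqrt{2H^3}}\,d^{3/2}\qquad\hbox{as}\quad d\longrightarrow\infty.
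\end{equation}
This prediction has been tested numerically in \cite{HKMT,AKP,He}, using tables that now reach genus~$83$. By~\eqref{cast_e}, individual terms of $\Om(d,0)$ for the quintic are as large as~$4^{d^2/10}$. Thus, already the upper bound in~\eqref{kkv_e} asserts an almost complete cancellation between curves of different genera. For $K3\!\times\!E$, the analogous growth can be studied through an exact modular formula~\cite{ObP}. No such formula is available for the quintic, and we know of no earlier bound of the form $\exp(o(d^2))$ for its BPS indices.

In this paper we prove the upper bound with the predicted exponent~$3/2$. We do not prove a lower bound on~$|\Om|$, and we do not obtain the constant in~\eqref{kkv_e}. The consequences for curve counts are stated in Subsection~\ref{bps_subs}. They follow from the estimates for stable pairs stated in Subsection~\ref{res_subs}, which are proved in Sections~\ref{toric_sec}-\ref{cicy_sec}.

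\subsection{BPS Indices vs.~Gopakumar-Vafa Invariants}
\label{bps_subs}

Consider a transverse complete intersection in $\prod_i\bP^{m_i}$ of hypersurfaces of multidegrees $(d_{ij})_i$, with $d_{ij}\ge0$ and $\sum_jd_{ij}=m_i+1$. Its \textsf{graph} has a vertex for each factor, a vertex for each hypersurface, and $d_{ij}$ edges joining the $i$th factor to the $j$th hypersurface. By a \textsf{CICY} we mean such a complete intersection of dimension three with connected graph; the last condition only excludes products. Throughout the paper, curve classes are taken modulo torsion, and $\deg\be$ is the degree with respect to a fixed ample line bundle.

\begin{thm}\label{main_thm}
For every CICY $X$, there exists $C\in\R^+$ such that
$$\big|\Om(\be,m)\big|\le\exp\big(C(\deg\be)^{3/2}\big)$$
for all nonzero effective classes $\be$ and all $m\in\Z$.
\end{thm}

Denef and Moore~\cite{DM} ask for the exponent $k$ such that the logarithm of the Donaldson-Thomas invariant of charge $(\la^2\be,\la^3n)$ grows like~$\la^k$. The entropy of black holes suggests $k=3$. The next statement gives $k\le3$.

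\begin{crl}\label{dt_crl}
For every CICY $X$, there exists $C\in\R^+$ such that the rank-one Donaldson-Thomas invariants of $X$ satisfy
$$\big|I_{n,\be}\big|\le\exp\big(C(\deg\be)^{3/2}+C|n|^{2/3}\big).$$
\end{crl}

Theorem~\ref{main_thm} also determines the size of the Gopakumar-Vafa invariants when $g$ is proportional to~$d^2$. For $s\in[0,1]$, let
$$\sigma(s)=(1+s)\log(1+s)-(1-s)\log(1-s)-2s\log(2s).$$

\begin{crl}\label{quintic_crl}
Let $X$ be the quintic threefold, $d\ge10$ be divisible by~$5$, and $D=(d^2+5d+20)/10$. There exists $C\in\R^+$ independent of $d$ such that
\begin{equation}\label{shape_e}
\log|n_{g,d}|\le D\,\sigma\big((g+1)/D\big)+Cd^{3/2}\qquad\forall~g<D.
\end{equation}
For every $\vartheta\in(0,1)$, there exist $g_d\sim\vartheta d^2/10$ such that $\log|n_{g_d,d}|\sim\sigma(\vartheta)d^2/10$ as $d\longrightarrow\infty$. In particular,
$$\max_g\,\log|n_{g,d}|\sim\frac{\log\varphi}{5}\,d^2,\qquad\hbox{where}\quad\varphi=\frac{1+\sqrt5}{2}.$$
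\end{crl}

\subsection{Stable Pairs and Tame Series}

From now on, a \textsf{threefold} is smooth, connected, and projective over~$\C$. For a threefold~$Y$, let $P_n(Y,\be)$ be the moduli space of stable pairs $\cO_Y\longrightarrow F$ with $\chi(F)=n$ and $[F]=\be$; see~\cite{PT1}. It carries a virtual class of dimension $-K_Y\!\cdot\!\be$ and a universal sheaf~$\bF$. For $j\ge0$ and
$$\ga\in H^+(Y)\equiv H^2(Y;\Q)\oplus H^4(Y;\Q)\oplus H^6(Y;\Q),$$
the descendant $\tau_j(\ga)$ is the push-forward of $\ch_{j+2}(\bF)\ga$ to $P_n(Y,\be)$. Fix a finite set of homogeneous classes spanning~$H^+(Y)$. A \textsf{monomial} is a product $a=\tau_{j_1}(\ga_1)\cdots\tau_{j_r}(\ga_r)$, possibly empty, with all $\ga_i$ in this set. We put
$$|a|=\sum_i(j_i+1)\qquad\hbox{and}\qquad
\lr{a}^Y_\be=\sum_nq^n\int_{[P_n(Y,\be)]^\vir}a.$$

\begin{dfn}\label{tame_dfn}
A family of Laurent series $f_\iota\in\Q((q))$, with assigned \textsf{sizes} $N_\iota\in\Z^+$, is \textsf{tame} if there exists $C$ such that the coefficient of $q^n$ in every $f_\iota$ vanishes for $n<-CN_\iota^2$ and has absolute value at most
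$$\exp\big(CN_\iota^{3/2}\big)\,\big(2+|n|\big)^{CN_\iota}.$$
A threefold $Y$ is \textsf{tame} if the series $\lr{a}^Y_\be$, with $\be\neq0$ effective and with the sizes $\deg\be+|a|$, form a tame family.
\end{dfn}

A power series in variables of positive integer weights, with coefficients in $\Q((q))$, is called \textsf{tame} if the coefficients of its nonconstant monomials form a tame family, the size of a coefficient being the weight of the monomial. We view $v^\be$ as the monomial whose exponents are the degrees of $\be$ on a fixed basis of ample classes.

\begin{lmm}\label{tame_lmm}
Let $c\in\R^+$ be fixed. Each of the following operations turns a tame family into a tame family:
\begin{enumerate}
\item[(1)] replacing the sizes $N_\iota$ by any $N_\iota'\ge N_\iota/c$;
\item[(2)] forming all finite products, with the sizes added;
\item[(3)] forming all sums $\sum_ic_iq^{k_i}f_{\iota_i}$, of size $N$, with $N_{\iota_i},|k_i|\le cN$ and $\sum_i|c_i|\le(N+1)^{cN}$.
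\end{enumerate}
Products, inverses, and logarithms of tame power series with constant term~$1$ are tame.
\end{lmm}

{\it Proof:} For $C,N\in\Z^+$, the coefficient of $q^n$ in
$$\cB_C(N)=\exp\big(CN^{3/2}\big)\,q^{-CN^2}(1-q)^{-CN}$$
is $\exp(CN^{3/2})\binom{n+CN^2+CN-1}{CN-1}$ if $n\ge-CN^2$. Since $(a/b)^b\le\binom ab\le a^b$ and $N\log N=O(N^{3/2})$, a family is tame if and only if, for some~$C$, each $f_\iota$ is majorized coefficientwise by $\cB_C(N_\iota)$. The coefficients of $\cB_C(N)$ are nondecreasing in~$n$. Thus, $\cB_C(N_1)\cB_C(N_2)$ is majorized by $\cB_C(N_1+N_2)$, with the same~$C$. This gives~(2), while (1) and~(3) are immediate. The last claim follows from (2) and~(3), because a monomial of weight $N$ has at most $N^N$ ordered factorizations into nonconstant monomials.

In particular, the tameness of $Y$ does not depend on the ample class or on the spanning set. It is preserved by smooth projective deformations, since the invariants are.

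\subsection{Main Results}
\label{res_subs}

\begin{thm}\label{toric_thm}
Every toric threefold is tame.
\end{thm}

By a \textsf{degeneration} of a threefold $Y$ we mean a flat projective morphism from a smooth fourfold $\cY$ to a smooth curve, which is smooth away from one fiber~$Y_0$, has $Y$ as another fiber, and has finite monodromy on $H^2(Y;\Q)$. The last condition is automatic if $h^{2,0}(Y)=0$, since the monodromy then preserves an ample class and a definite form on its orthogonal complement.

\begin{thm}\label{surgery_thm}
A threefold $Y$ is tame in each of the following cases:
\begin{enumerate}
\item[(1)] $Y$ degenerates to a variety $Y_0$ which has only ordinary double points and admits a tame projective small resolution;
\item[(2)] $Y$ degenerates to a transverse union of two tame threefolds along a K3 surface;
\item[(3)] $Y$ is the blowup of a tame threefold $Y'$ along a smooth curve contained in a smooth K3 surface $S\subset Y'$.
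\end{enumerate}
\end{thm}

\begin{thm}\label{cicy_thm}
Every CICY is tame.
\end{thm}

Theorem~\ref{toric_thm} is the source of the exponent. In $K$-theory, a torus-fixed pair of degree $d$ is a sum of at most $d$ line bundles on invariant lines, indexed by the boxes of Young diagrams. The logarithm of its localization weight is a sum of about $d^2$ pairwise interactions, in the spirit of~\cite{NO}. For a suitable Diophantine choice of the equivariant parameters, two boxes interact appreciably only if they lie in a common strip of irrational slope. Such a strip contains only $O(\sqrt d)$ boxes of a Young diagram with $d$ boxes.

The passage from toric threefolds to complete intersections by degenerations goes back to Maulik-Pandharipande~\cite{MP} and Pandharipande-Pixton~\cite{PP2}. Their inductions invert triangular systems whose size grows with the degree, and we do not know how to carry an estimate through these inversions. We instead cut only along surfaces that the relevant curves miss and along K3 surfaces. For the latter, the vanishing theorem in~\cite{PP1} and Markman's formula for the diagonal~\cite{Ma} make the inverse explicit. The proof of Theorem~\ref{surgery_thm}(1) follows the dimension count of Li-Ruan~\cite{LR} and Hu-Li~\cite{HL}. The locality argument in Subsection~\ref{blowup_subs} is modeled on~\cite{LeP}.

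\section{Proof of Theorem~\ref{toric_thm}}
\label{toric_sec}

\subsection{Notation: Torus-Fixed Pairs}

Let $Y$ be a toric threefold, $d=\deg\be\ge1$, and $L=2+d+|n|$. In this section, $c$ denotes positive constants that depend only on $Y$, the ample class, and the spanning set. We identify the weight lattice of the torus with $\Z^3$ and write $z^w$ for the character of weight~$w$. Each fixed point $\al$ has an invariant chart with coordinates $x_1,x_2,x_3$, whose weights $e_1,e_2,e_3$ form a basis of~$\Z^3$; the fiber of $K_Y$ at $\al$ has weight $\kappa=e_1+e_2+e_3$. The invariant curves are called \textsf{edges}. If the coordinate along an edge has weight $e$ at one end, it has weight $-e$ at the other end, and the remaining weights at the two ends agree modulo~$e$.

We use the following description of the fixed locus of $P_n(Y,\be)$, due to Pandharipande and Thomas \cite[Theorem 1 and Section 2]{PT2}. A fixed pair assigns a Young diagram $\mu_\ell\subset\Z_{\ge0}^2$ to each edge~$\ell$, so that $\sum|\mu_\ell|[\ell]=\be$. Let $\mu^1,\mu^2,\mu^3$ be the diagrams at~$\al$, and let $M_i$ be the module with the monomial basis indexed by the two-sided cylinder with axis $\Z e_i$ and cross-section~$\mu^i$. On the chart at~$\al$, the sheaf $F$ is a finitely generated graded submodule of $M_1\oplus M_2\oplus M_3$. The section is $(1,1,1)$, and its cokernel $Q_\al$ has finite length. A weight is \textsf{labelled} if it lies in all three cylinders and has multiplicity one in~$Q_\al$.

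Each connected component $\Pi$ of the fixed locus is, as a scheme, a product of projective lines. It is determined by the diagrams and by the characters of the modules~$Q_\al$. Its factors correspond to some of the connected components of the sets of labelled weights. For a weight in such a component, the weight spaces of $Q_\al$ form the tautological line bundle of the corresponding factor. All other weight spaces are constant over~$\Pi$.

\begin{lmm}\label{fixed_lmm}
The space $P_n(Y,\be)$ is empty if $n<-cd^2$. Its fixed locus has at most $L^{cd}$ components, each of dimension at most~$cd$. For every fixed pair,
\begin{equation}\label{lines_e}
[F]=\sum_\ell\sum_{s\in\mu_\ell}[\cL_{\ell,s}]
\end{equation}
in the equivariant $K$-theory of $Y$, where $\cL_{\ell,s}$ is an equivariant line bundle on~$\ell$. At an end of $\ell$ at which $\ell$ is the $x_1$-axis, its weight is $he_1+s_1e_2+s_2e_3$ with $|h|\le L^c$.
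\end{lmm}

{\it Proof:} Filter $F$ at $\al$ by its intersections with $M_1$ and $M_1\oplus M_2$. The successive quotients are finitely generated graded submodules of $M_1,M_2,M_3$. A weight of $M_i$ whose $i$th coordinate is at least $d$ lies in no other cylinder, so it occurs in the $i$th quotient. Hence, for each $s\in\mu^i$, the weights of this quotient over $s$ are those whose $i$th coordinate is at least some integer $h=h(s)\le d$. Weights with a negative coordinate survive in $Q_\al$, so $h\ge-\textnormal{length}\,Q_\al$. The two heights at the ends of $\ell$ define~$\cL_{\ell,s}$. The two sides of~\eqref{lines_e} agree at all fixed points and are therefore equal.

Apply this to the structure sheaf of the support of~$F$. All heights then lie in $[0,d]$, so the line bundles have degrees at least~$-cd$. It follows that
$$n\ge-cd^2+\sum_\al\textnormal{length}\,Q_\al.$$
This gives the bound on~$h$. It also gives the first claim, since a nonempty projective moduli space has a fixed point. There are at most $c^d$ choices for the diagrams and at most $L^{cd}$ choices for the heights, and these determine~$\Pi$.

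Finally, a line parallel to $e_1$ meets the intersection of the three cylinders in an interval. The multiplicity of a weight in $Q_\al$ is nondecreasing along this interval, so the labelled weights on the line are consecutive. There are at most $|\mu^1|\le d$ such lines, which bounds $\dim\Pi$.

\subsection{Outline of the Proof of Theorem~\ref{toric_thm}}

Let $\theta=\sqrt[3]2$ and $\xi=(1,\theta,\theta^2)$. We evaluate the equivariant parameters by the homomorphism
$$t\!:\Z^3\longrightarrow\C,\qquad t(w)=(w_2-\theta w_1)+\mathfrak i\,(w_3-\theta^2w_1).$$
The kernel of its extension to $\R^3$ is~$\R\xi$. For the direction $e$ of an edge, put
$$\la_e(w)=\det(w,e,\xi).$$
Up to a constant factor, $|\la_e(w)|$ is the distance from the origin to the line $t(w)+\R\,t(e)$. If $w\not\in\Z e$, then $\la_e(w)$ is a nonzero element of $\Z[\theta]$ whose conjugates are at most~$c|w|$. Since its norm is a nonzero integer,
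\begin{equation}\label{dioph_e}
|\la_e(w)|\ge c^{-1}|w|^{-2}~~\forall\,w\not\in\Z e,\qquad
|t(w)|\ge c^{-1}|w|^{-2}~~\forall\,w\neq0.
\end{equation}
Define an additive function $\La$ on virtual characters by
$$\La(z^w)=\log|t(w)|\quad\hbox{if}~w\neq0,\qquad\La(1)=0.$$
The virtual tangent space at a fixed pair is
\begin{equation}\label{tvir_e}
T^\vir=\chi(\cO,F)+\chi(F,\cO)-\chi(F,F).
\end{equation}

\begin{prp}\label{energy_prp}
For every fixed pair, $\big|\La(T^\vir)\big|\le cd\big(\sqrt d+\log L\big)$.
\end{prp}

This proposition is proved in Subsection~\ref{energy_subs}; we now deduce Theorem~\ref{toric_thm} from it. We can assume that the degree of the monomial $a$ equals the virtual dimension. After lifting the classes $\ga_i$ equivariantly, the integral of $a$ is then independent of the equivariant parameters. By the virtual localization formula~\cite{GP}, it is the sum over $\Pi$ of
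\begin{equation}\label{loc_e}
\int_\Pi\frac{e(\textnormal{Ob})\,a}{e(T^{\textnormal{mov}})},
\end{equation}
evaluated at~$t$. Here $T^{\textnormal{fix}}$ and $T^{\textnormal{mov}}$ are the fixed and moving parts of $T^\vir|_\Pi$, and the class of the bundle $\textnormal{Ob}$ is $T\Pi-T^{\textnormal{fix}}$.

Let $\eta_i$ be the point classes of the factors of~$\Pi$. The class of $\bF$ over $\Pi$ differs from~\eqref{lines_e} by at most $cd^3$ skyscraper sheaves, each multiplied by $\cO(-\eta_i)-\cO$. Thus, $T^\vir|_\Pi$ and the restrictions of $\bF$ to the fixed points of $Y$ are signed sums of at most $L^c$ line bundles $z^w\mathcal A$, with $|w|\le L^c$ and with $c_1(\mathcal A)$ of the form $0$, $\pm\eta_i$, or $\eta_i-\eta_j$.

Give $H^*(\Pi;\C)$ the weighted $\ell^1$-norm in which a product of $k$ distinct classes $\eta_i$ has norm~$\delta^k$, with $\delta=L^{-c'}$. This norm is submultiplicative. Up to sign, $1/e(T^{\textnormal{mov}})$ is the product of a number of absolute value $\exp(-\La(T^\vir))$ and of at most $L^c$ factors $(1\pm c_1(\mathcal A)/t(w))^{\pm1}$. By~\eqref{dioph_e}, the product of these factors has norm at most~$2$ if $c'$ is sufficiently large. The same holds for the total Chern class of $\textnormal{Ob}$, and hence for its Euler class. By localization on~$Y$, the norm of $\tau_j(\ga)$ is at most $L^{c(j+1)}$. Therefore, \eqref{loc_e} is bounded by
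$$4\,\delta^{-\dim\Pi}L^{c|a|}\exp\big(-\La(T^\vir)\big).$$
By Lemma~\ref{fixed_lmm} and Proposition~\ref{energy_prp}, the sum over $\Pi$ is at most $\exp(cd^{3/2})L^{c(d+|a|)}$. This implies that $Y$ is tame.

\subsection{Lattice Points in Strips}

For $x\in\R$, let
$$\phi(x)=\frac1{1+x^2}+\min\big(\log^+(1/|x|),\log L\big).$$

\begin{lmm}\label{strip_lmm}
Let $e_1,e_2,e_3$ be the weights at a fixed point and $\la(s)=\la_{e_1}(s_1e_2+s_2e_3)$. For every Young diagram $\mu$ and every $r\in\R$,
$$\sum_{s\in\mu}\phi\big(\la(s)-r\big)\le c\big(\sqrt{|\mu|}+\log L\big).$$
\end{lmm}

{\it Proof:} We first show that for every interval $J$ of length $\epsilon\le2$
\begin{equation}\label{strip_e}
\#\{s\in\mu\!:\la(s)\in J\}\le c\big(1+\sqrt{\epsilon|\mu|}\big).
\end{equation}
After subdividing $J$, we can assume that $\epsilon$ is small. By~\eqref{dioph_e}, any two of the points counted are at distance at least $c^{-1}\epsilon^{-1/2}$. Both coefficients of $\la$ are nonzero, so {\it each} coordinate of their difference is at least $A=c^{-1}\epsilon^{-1/2}$ in absolute value, after increasing~$c$. Suppose there are more than $2k$ such points. At most $k$ of them have the first coordinate less than~$kA$, and likewise for the second coordinate. Hence, one of them has both coordinates at least~$kA$. Since $\mu$ is a Young diagram, $|\mu|\ge(kA)^2$. This proves~\eqref{strip_e}.

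The first term of $\phi$ is handled by applying~\eqref{strip_e} to the intervals of length one. The sum of the second terms equals
$$\int_{1/L}^1\#\{s\in\mu\!:|\la(s)-r|<\epsilon\}\,\frac{d\epsilon}\epsilon,$$
which is at most $c(\log L+\sqrt{|\mu|})$ by~\eqref{strip_e}.

\begin{lmm}\label{diff_lmm}
Fix the direction $e$ of an edge, $c_1\in\R^+$, and $u_1,\ldots,u_r\in\Z^3$. Let $D=\prod_i(1-z^{u_i})$, and let $\Phi(w)$ be the sum of $\phi(\la_e(w+u))$ over all subset sums $u$ of the~$u_i$. There exists $c$ such that for all $|w|\le L^{c_1}$
\begin{alignat*}{2}
\sum_{|m|\le L^{c_1}}\big|\La(z^{w+me}D)\big|&\le c\log L&\qquad&\hbox{if}~r=1,\\
\big|\La(z^wD)\big|&\le c\,\Phi(w)&&\hbox{if}~r=2,\\
\sum_{m\in\Z}\big|\La(z^{w+me}D)\big|&\le c\,\Phi(w)&&\hbox{if}~r=3.
\end{alignat*}
\end{lmm}

{\it Proof:} The number $\La(z^wD)$ is an $r$-fold difference of $\log|\cdot|$ at~$t(w)$. Thus, there is a constant $R\ge1$ such that
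$$\big|\La(z^wD)\big|\le c\,|t(w)|^{-r}\qquad\hbox{if}~~|t(w)|\ge R.$$
Suppose $|t(w)|<R$ and $|w|\le L^c$. By~\eqref{dioph_e}, every nonzero $w+u$ satisfies
$$c^{-1}\max\big(|\la_e(w+u)|,L^{-c}\big)\le|t(w+u)|\le c.$$
It follows that $|\La(z^wD)|\le c\,\Phi(w)\le c\log L$. These two estimates give the claim for $r=2$.

The points $t(w+me)$ are equally spaced on a line whose distance from the origin is proportional to~$|\la_e(w)|$. Boundedly many of them lie in the disk of radius~$R$; for these, $|w+me|\le L^c$ and $\Phi(w+me)=\Phi(w)$. The sum of $|t(w+me)|^{-r}$ over the remaining points is at most $c/(1+\la_e(w)^2)$ if $r=3$. It is at most $c\log L$ if $r=1$ and $|m|\le L^{c_1}$.

\subsection{Proof of Proposition~\ref{energy_prp}}
\label{energy_subs}

The function $\La$ is invariant under dualization. By~\eqref{tvir_e} and Serre duality,
$$\La(T^\vir)=\La\big(\chi(F(1-K_Y))\big)-\tfrac12\La\big(\chi(F,F(1-K_Y))\big).$$
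We substitute~\eqref{lines_e}, which has at most $d$ terms.

If $\cL$ is one of these terms, $\chi(\cL)$ is up to sign a sum of characters $z^{w+me}$ over an interval of integers $|m|\le L^c$. The character $\chi(\cL K_Y)$ differs from $z^\kappa\chi(\cL)$ by boundedly many monomials. By the $r=1$ case of Lemma~\ref{diff_lmm} and~\eqref{dioph_e}, the first term above is at most $cd\log L$ in absolute value.

It remains to fix $\cL$ and an edge $\ell'$ and to show that
\begin{equation}\label{pair_e}
\sum_{s\in\mu_{\ell'}}\big|\La(G_s)\big|\le c\big(\sqrt d+\log L\big),
\qquad\hbox{where}\quad G_s=\chi\big(\cL,\cL_{\ell',s}(1-K_Y)\big).
\end{equation}
We compute $G_s$ by the localization formula $\chi(\mathcal G)=\sum_\al\mathcal G|_\al/\prod_i(1-z^{e_i})$. A line bundle of weight $w$ on the $x_1$-axis restricts to $z^w(1-z^{e_2})(1-z^{e_3})$ at~$\al$. If the edge $\ell$ supporting $\cL$ is disjoint from~$\ell'$, then $G_s=0$.

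Suppose $\ell$ and $\ell'$ are the $x_1$- and $x_2$-axes at~$\al$. If $w$ and $w_s$ are the weights of $\cL$ and $\cL_{\ell',s}$ at~$\al$, then
$$G_s=-z^{w_s-w-e_2}(1-z^{-e_3})(1-z^\kappa).$$
We apply the $r=2$ case of Lemma~\ref{diff_lmm} with $e=e_2$. The number $\la_{e_2}(w_s)$ depends only on $s$ and not on the height. Thus, \eqref{pair_e} follows from Lemma~\ref{strip_lmm}.

Finally, suppose $\ell=\ell'$ is the $x_1$-axis at~$\al$, and put $e=e_1$. Let $w$ and $w'$ be the weights of $\cL^*\otimes\cL_{\ell,s}$ at the two ends of~$\ell$. Put
$$D=(1-z^{-e_2})(1-z^{-e_3})(1-z^\kappa),$$
and let $D'$ be the analogous product at the other end. Then,
$$(1-z^e)\,G_s=z^wD-z^{w'+e}D'.$$
The right-hand side vanishes to order three at the identity of the torus. The Laurent polynomial $G_s$ therefore has rank zero, and so $\La(z^{ke}G_s)\longrightarrow0$ as $k\longrightarrow\infty$. Since
$$G_s=z^{ke}G_s+\sum_{m=0}^{k-1}z^{me}\big(z^wD-z^{w'+e}D'\big),$$
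we conclude that
$$\big|\La(G_s)\big|\le\sum_{m\in\Z}\big|\La(z^{w+me}D)\big|+\sum_{m\in\Z}\big|\La(z^{w'+me}D')\big|.$$
We have $\la_e(w')=\la_e(w)=\la(s)-r$, with $r$ depending only on~$\cL$. The $r=3$ case of Lemma~\ref{diff_lmm} and Lemma~\ref{strip_lmm} again give~\eqref{pair_e}.

\section{Proof of Theorem~\ref{surgery_thm}}

\subsection{Summary}

In the first two cases of Theorem~\ref{surgery_thm}, the local monodromy around $Y_0$ is unipotent on $H^2(Y;\Q)$ and hence trivial. After a base change unramified at~$Y_0$, we can assume that the entire monodromy on $H^2(Y;\Q)$ is trivial. By the global invariant cycle theorem, $H^2(Y;\Q)$ is then a quotient Hodge structure of the cohomology of a smooth compactification of~$\cY$. Thus, every class in $H^+(Y)$ extends to~$\cY$, by Hard Lefschetz, and every divisor class extends to a rational divisor class. In particular, a curve class in $Y$ is determined by its degrees on line bundles on~$\cY$.

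Suppose the special fiber is a transverse union $Y_1\cup_DY_2$. For a class $\zeta$ on the Hilbert scheme $D^{[k]}$, let $\lr{a|\zeta}^{Y_i/D}_{\be_i}$ be the generating series of the relative invariants with the boundary condition~$\zeta$. The degeneration formula of~\cite{LW} and \cite[Section 3.9]{MPT} states that
\begin{equation}\label{degen_e}
\lr{a}^Y_\be=\sum q^{-k}\Big(\lr{a_1|\cdot}^{Y_1/D}_{\be_1}\otimes\lr{a_2|\cdot}^{Y_2/D}_{\be_2}\Big)(\Delta_k).
\end{equation}
The sum is over the distributions of the factors of $a$ between $Y_1$ and $Y_2$ and over the splittings of $\be$ with $\be_1\!\cdot\!D=\be_2\!\cdot\!D=k\ge0$, and $\Delta_k$ is the diagonal class of~$D^{[k]}$. We call $k$ the \textsf{level}.

In Subsection~\ref{conifold_subs}, only level zero contributes. In Subsection~\ref{k3_subs}, all levels contribute, but~\eqref{degen_e} can be rewritten in terms of absolute invariants. This reduces the third case of the theorem to the blowup of a $\bP^1$-bundle over a K3 surface, which is treated in Subsection~\ref{blowup_subs}.

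\subsection{Conifold Transitions}
\label{conifold_subs}

Let $\tilde Y\longrightarrow Y_0$ be the small resolution, with the exceptional curves~$\ell_i$. Let $\hat Y$ be the blowup of $Y_0$ at its double points, $E\subset\hat Y$ be the exceptional divisor, and $\pi\!:\hat Y\longrightarrow\tilde Y$ be the natural map. Both $Y$ and $\tilde Y$ degenerate to unions $\hat Y\cup_EV$. For~$Y$, we make a base change of order two and blow up the singular points; $V$ is a disjoint union of quadric threefolds. For~$\tilde Y$, we deform to the normal cones of the curves~$\ell_i$; $V$ is a disjoint union of copies of $\bP(\cO(-1)^{\oplus2}\oplus\cO)$. In both cases, $-K_V=3E$.

We use the insertions pulled back from~$Y_0$. They have positive degree, so they vanish on~$V$. The relative moduli space of $V$ at level $k$ has virtual dimension~$3k$, while $\dim E^{[k]}=2k$. Thus, only level zero contributes to~\eqref{degen_e}. At this level, the quadrics contain no curves. The other choice of $V$ contains only the multiples of the curves~$\ell_i$, whose contribution is the well-known series of the resolved conifold~\cite{PT1}. Therefore,
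\begin{gather*}
\lr{a}^Y_\be=\sum_{\hat\be\mapsto\be}\lr{a|1}^{\hat Y/E}_{\hat\be},\\
\sum_{\hat\be}\lr{a|1}^{\hat Y/E}_{\hat\be}v^{\pi_*\hat\be}
=\bigg(\sum_{\tilde\be}\lr{a}^{\tilde Y}_{\tilde\be}v^{\tilde\be}\bigg)\prod_i\prod_{j\ge1}\big(1-(-q)^jv^{\ell_i}\big)^{-j},
\end{gather*}
where $\hat\be$ runs over the effective classes with $\hat\be\!\cdot\!E=0$. The product is a tame series. By Lemma~\ref{tame_lmm}, the coefficients of $v^{\tilde\be}$ in the second identity form a tame family, with the sizes $\deg\tilde\be+|a|$.

If $H$ is a relatively ample class on~$\cY$, then $MH-E$ is ample on $\hat Y$ for $M$ large. Its degree on $\hat\be$ is $M\deg\be$, so $\deg\pi_*\hat\be\le c\deg\be$. Hence, $\lr{a}^Y_\be$ is a sum of polynomially many of these coefficients, each of size at most $c(\deg\be+|a|)$. This proves Theorem~\ref{surgery_thm}(1).

\subsection{Gluing along K3 Surfaces}
\label{k3_subs}

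Let $S$ be a projective K3 surface, $\cN$ be a line bundle on~$S$, and
$$\rho\!:\bP_S=\bP(\cO\oplus\cN)\longrightarrow S$$
be the associated bundle, with its two sections~$S_\pm$. We use the K3 vanishing of \cite[Section 4.3]{PP1}, attributed there to Thomas. The stable pair invariants of~$\bP_S$, and of $\bP_S$ relative to~$S_-$, vanish unless $\be$ is $k$ times the fiber class and $n=k$. In the remaining case, both moduli spaces are $S^{[k]}$, and the pairs are pulled back from~$S$.

Fix a homogeneous basis of $H^*(S;\Q)$, and let $b$ denote a monomial in the symbols $\tau_j(\ga)$ with $\ga$ in this basis. Let $b^{[k]}\in H^*(S^{[k]};\Q)$ be the corresponding class, defined using the structure sheaf of the universal subscheme in place of~$\bF$. On $S^{[k]}$, a descendant $\tau_j(\eta)$ of $\bP_S$ equals $\tau_j(\rho_*\eta)^{[k]}$.

\begin{lmm}\label{bundle_lmm}
The threefold $\bP_S$ is tame.
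\end{lmm}

{\it Proof:} It is sufficient to show that $|\int b^{[k]}|\le(c(k+1))^{c|b|}$. Give $H^*(S^{[k]};\Q)$ the $\ell^1$-norm of the basis of monomials in the Nakajima creation operators $\mathfrak a_{-m}(\ga)$. In this norm, $\|1\|\le1$, and integration is a functional of norm one. For $\ga$ in the basis and $0<|m|\le k$, the operator $\mathfrak a_m(\ga)$ has norm at most $ck$ on the cohomology of the Hilbert schemes of at most $k$ points.

Since $\textnormal{td}(S)=1+2\,\textnormal{pt}$, multiplication by $\tau_j(\ga)^{[k]}$ is $\mathfrak G_j(\ga)-2\mathfrak G_{j-2}(\ga\cdot\textnormal{pt})$, where $\mathfrak G_j$ is the Chern character operator of~\cite{LQW}. By \cite[Theorem 4.6]{LQW} and $K_S=0$, $\mathfrak G_j(\ga)$ is a sum of normally ordered products $\mathfrak a_{m_1}\cdots\mathfrak a_{m_r}$ with $\sum m_i=0$. Each is evaluated on the push-forward to the small diagonal of $S^r$ of either $\ga$, with $r=j+2$, or $c_2(S)\ga$, with $r=j$. The coefficients are at most $2+\sum m_i^2$. Only the terms with all $|m_i|\le k$ act nontrivially, and the diagonal classes have $\ell^1$-norm at most~$c^{r+1}$. Thus, multiplication by $\tau_j(\ga)^{[k]}$ has norm at most $(ck)^{c(j+1)}$.

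\begin{lmm}\label{diag_lmm}
There are $c_{b,b'}\in\Q$ such that
$$\Delta_k=\sum_{|b|+|b'|\le4k}c_{b,b'}\,b^{[k]}\otimes b'^{[k]}
\qquad\hbox{and}\qquad\sum|c_{b,b'}|\le c^k(2k)!\,.$$
\end{lmm}

{\it Proof:} By \cite[Theorem 1]{Ma}, $\Delta_k=c_{2k}(\mathcal E)$, where $\mathcal E=-R\Hom_S(\mathcal I,\mathcal I')$ and $\mathcal I,\mathcal I'$ are the universal ideal sheaves of the two factors. By Grothendieck-Riemann-Roch, $\ch_m(\mathcal E)$ with $m\ge1$ is a combination of classes $b^{[k]}\otimes b'^{[k]}$ with $|b|+|b'|\le2m$. The absolute values of its coefficients add up to at most~$cm$. The claim now follows from $c(\mathcal E)=\exp\sum_{m\ge1}(-1)^{m-1}(m-1)!\,\ch_m(\mathcal E)$.

Suppose $\iota\!:S\longrightarrow Y_i$ is an embedding into a threefold. Denote by $\iota_*b$ the insertion obtained from $b$ by replacing each $\ga$ with $\iota_*\ga\in H^+(Y_i)$. We apply~\eqref{degen_e} to the deformation of $Y_i$ to the normal cone of~$S$. We extend the classes in $a$ by pullback and the classes $\iota_*\ga$ along the proper transform of $S\times\C$. The latter restrict to zero on $Y_i$ and to classes supported on $S_+$ in~$\bP_S$. Since $\rho_*\rho^*=0$, the K3 vanishing gives
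$$\lr{a\cdot\iota_*b}^{Y_i}_\be=\lr{a|b^{[k]}}^{Y_i/S}_\be,\qquad\hbox{if}\quad k=\be\!\cdot\!S\ge0.$$
By Lemma~\ref{diag_lmm}, the formula~\eqref{degen_e} for $Y_1\cup_SY_2$ thus becomes
\begin{equation}\label{glue_e}
\lr{a}^Y_\be=\sum q^{-k}\sum_{b,b'}c_{b,b'}\,\lr{a_1\cdot\iota_*b}^{Y_1}_{\be_1}\,\lr{a_2\cdot\iota_*b'}^{Y_2}_{\be_2}.
\end{equation}
Here $k\le c\deg\be$, there are polynomially many splittings of~$\be$, and there are at most $2^{|a|}$ distributions of~$a$. Rewriting the insertions in terms of the spanning sets of $Y_1$ and $Y_2$ costs a factor of at most $c^{|a|+k}$. Theorem~\ref{surgery_thm}(2) now follows from Lemma~\ref{tame_lmm}.

\subsection{Blowups along Curves}
\label{blowup_subs}

Let $B$ be a smooth projective surface with a line bundle~$\cN$, and let $\Si\subset B$ be a smooth curve, connected or empty. We denote by
$$\rho\!:T(B,\Si)\longrightarrow B$$
the blowup of $\bP(\cO\oplus\cN)$ along the copy of $\Si$ in the section~$B_+$. The proper transforms of the two sections are again denoted by~$B_\pm$. The fibers of $\rho$ over $\Si$ are nodal, and their nodes form a curve $\Si_0\cong\Si$. The group $\C^*$ acts along the fibers, with the fixed locus $B_-\sqcup B_+\sqcup\Si_0$.

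\begin{prp}\label{tube_prp}
If $S$ is a K3 surface, then $T(S,\Si)$ is tame for all $\cN$ and~$\Si$.
\end{prp}

This implies Theorem~\ref{surgery_thm}(3). Blowing up one component at a time, we can assume that the center $\Si\subset S\subset Y'$ is connected. Blow up $Y'\times\C$ along $S\times0$ and then along the proper transform of $\Si\times\C$. The result is a degeneration of $Y$ to $Y'\cup_ST(S,\Si)$, to which Theorem~\ref{surgery_thm}(2) applies. For a center of genus~$g$, this argument uses only the genus-$g$ case of Proposition~\ref{tube_prp}.

We call a stable pair on $T=T(B,\Si)$ \textsf{central} if every irreducible component of its support either equals $\Si_0$ or is contracted by~$\rho$. The next lemma is a version of the cosection argument of \cite{Ch} and \cite[Section 4.3]{PP1}.

\begin{lmm}\label{cosec_lmm}
If $B$ is a K3 surface, the obstruction sheaf of $P_n(T,\be)$ has a $\C^*$-invariant cosection which is surjective at every pair that is not central.
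\end{lmm}

{\it Proof:} The pullback of the symplectic form of $B$ is an invariant section $\zeta$ of $\Om_T^2\cong\mathcal T_T\otimes K_T$. It is tangent to the fibers of $\rho$ and does not vanish outside of~$\Si_0$. Let $I=[\cO_T\longrightarrow F]$. Contracting the Atiyah class of $I$ with $\zeta$ gives an element of $\Ext^1(I,I\otimes K_T)$. By Serre duality, it defines a functional on the obstruction space $\Ext^2(I,I)_0$. The same construction with the universal complex gives the cosection. It is surjective unless the above element lies in the trace summand $H^1(K_T)$, in which case the element vanishes on every affine open set.

Suppose $Z$ is a component of the support which is different from $\Si_0$ and is not contracted. Choose a small affine neighborhood of a general point of~$Z$. On it, $I$ is an ideal sheaf and $\zeta$ is a nowhere zero vertical vector field. Our element is the image of $\zeta\in\Hom(I,\cO/I)$ in $\Ext^1(I,I)$. This map is injective, because $\Hom(I,I)=\Hom(I,\cO)$. If the element vanishes, then $\zeta$ preserves~$I$. In characteristic zero it then preserves the radical of $I$ and is tangent to~$Z$, which is impossible.

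By~\cite{KL}, a surjective cosection forces the virtual class to vanish. Thus, if $B$ is a K3 surface, only the classes of central pairs have nonzero invariants; they satisfy $\rho_*\be\in\Z[\Si]$.

Fix a list of homogeneous even classes $\ga_l$ on~$B$. Let $\eta_1,\eta_2,\ldots$ be the list of the classes $\rho^*\ga_l\cdot[B_\pm]$ and of the classes $\rho^*\ga_l$ of positive degree. If the $\ga_l$ span the even cohomology of~$B$, the $\eta_i$ span~$H^+(T)$. Define
$$\cZ(B,\Si)=\sum_{m\ge0}\,\sum_{\rho_*\be=m[\Si]}y^mx_-^{\be\cdot B_-+c_0m}x_+^{\be\cdot B_++c_0m}
\Big\langle\exp\sum_{j,i}t_{j,i}\tau_j(\eta_i)\Big\rangle^T_\be,$$
with only $m=0$ allowed if $\Si=\eset$. The variables $y,x_\pm$ have weight~$1$, and $t_{j,i}$ has weight~$j+1$.

We use this series only if $\Si=\eset$, $\Si^2<0$, or $B$ is a K3 surface. Every contributing class is then represented by curves in $\rho^{-1}(\Si)$ and in the fibers. For $c_0$ large, the exponents are thus nonnegative, and their sum is comparable to~$\deg\be$. They also determine~$\be$. It follows that $\cZ(B,\Si)$ is tame if $T$ is. The converse holds if $B$ is a K3 surface and the $\ga_l$ span its cohomology.

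\begin{lmm}\label{local_lmm}
Suppose $(B,\Si,\cN,\ga_l)$ and $(B',\Si',\cN',\ga_l')$ have the same genus of the curve, the same numbers $\Si^2$ and $\cN\!\cdot\!\Si$, and the same restrictions $\ga_l|_\Si\in H^0\oplus H^2\cong\Q^2$, with $\deg\ga_l=\deg\ga_l'$. If either $\Si^2<0$ or both $B$ and $B'$ are K3 surfaces, then
$$\frac{\cZ(B,\Si)}{\cZ(B,\eset)}=\frac{\cZ(B',\Si')}{\cZ(B',\eset)}.$$
\end{lmm}

{\it Proof:} Deform $B$ to the normal cone of~$\Si$. The special fiber is $B\cup R$, where $R$ is a ruled surface over~$\Si$. The curve $\Si$ specializes to the section of $R$ disjoint from the double curve. Pulling back $\cN$ and the classes~$\ga_l$, we obtain degenerations
$$T(B,\Si)\rightsquigarrow T(B,\eset)\cup T(R,\Si)\qquad\hbox{and}\qquad
T(B,\eset)\rightsquigarrow T(B,\eset)\cup T(R,\eset).$$
The data on $R$ are pulled back from~$\Si$, so the listed invariants determine them up to deformation. It is sufficient to show that only the terms of level zero in which the curve on the first component is contracted by $\rho$ need to be considered in~\eqref{degen_e}. The two series then factor with the same first factor, and their ratio depends only on the data on~$R$. For $\cZ(B,\eset)$ this is clear, since all curves are contracted.

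Suppose $\Si^2<0$. The class on the second component projects to a multiple of $\Si$ in~$B$. Therefore, the class on the first component projects to $m_1[\Si]$, for some $m_1\ge0$. The level is $m_1\Si^2\ge0$, so $m_1=0$.

Suppose $B$ is a K3 surface. We work $\C^*$-equivariantly, with the natural lifts of the classes~$\eta_i$. An invariant irreducible curve in $T$ either is contracted by $\rho$ or lies in the fixed locus. Thus, a fixed pair is central if and only if its support has no component in~$B_\pm$. Centrality is a closed condition, while the last condition is open. The central pairs therefore form a union of components of the fixed locus. By Lemma~\ref{cosec_lmm} and~\cite{KL}, the virtual classes of the other components vanish. Hence, the equivariant series is the sum of the residues at the central fixed pairs.

Consider now the moduli space of pairs on the expansions of the above degeneration. A central pair misses the double locus, because $\Si_0$ and the contracted curves do. Missing the double locus is an open condition. For a fixed pair satisfying it, centrality is again equivalent to having no component in the two sections. Thus, the central pairs form an open and closed subset of the fixed locus in the whole family. They have level zero, and their curves on the first component are contracted. The degeneration formula is an identity of equivariant cycles. We apply virtual localization to it and keep the residues along this subset, as is done for local curves in~\cite{OP}. This gives the required factorization, with the factors defined by residues. The two equivariant ratios are therefore equal. Both are regular in the equivariant parameter, which we then set to zero.

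We now prove Proposition~\ref{tube_prp} by induction on the genus $g$ of~$\Si$. By Lemma~\ref{bundle_lmm}, $\cZ(S,\eset)$ is tame for every K3 surface~$S$. By Lemmas~\ref{local_lmm} and~\ref{tame_lmm}, it is sufficient to find one admissible $(B',\Si',\cN')$ with the same numerical invariants for which $T(B',\Si')$ and $T(B',\eset)$ are tame. The rational classes $\ga_l'$ can always be chosen as required.

If $g=0$, then $\Si^2=-2$. We take $B'$ to be the Hirzebruch surface $\bF_2$ and $\Si'$ to be its negative section. Both threefolds are then toric, and Theorem~\ref{toric_thm} applies.

Suppose $g\ge1$. We first find a K3 surface $B'$ with a smooth genus-$g$ curve $\Si'$ such that some line bundle on $B'$ has degree one on~$\Si'$ and such that $|\Si'|$ contains a transverse union of smooth curves $\Si_1,\ldots,\Si_r$ of genera less than~$g$. Let $e\in\{0,1\}$, and let $s_0$ and $f$ be the section of square $-e$ and the fiber class of~$\bF_e$. Take $B'$ to be the double cover of $\bF_e$ branched along a smooth curve in $|\!-\!2K|$ which is bitangent to one fiber and, if $e=0$, also to one curve of the other ruling. Such a curve is given by $p^2+p'p''=0$, where $p$ is a general anticanonical section, $p'$ is the equation of the chosen one or two curves, and $p''$ is general. The preimage of each chosen curve consists of two smooth rational curves meeting transversally at two points.
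\begin{itemize}
\item If $g\ge2$, write $g=2a-e+1$ with $a\ge1$, and let $\Si'$ be the preimage of a general curve in $|s_0+af|$. The preimage of the union of a general curve in $|s_0|$ and $a$ general fibers has smooth components of genus at most one. A component of the split fiber has degree one on~$\Si'$.
\item If $g=1$, take $e=0$, and let $\Si'$ be the preimage of a general fiber. It is linearly equivalent to the split fiber. A component of the other split curve has degree one on~$\Si'$.
\end{itemize}
Choose $\cN'$ with $\cN'\!\cdot\!\Si'=\cN\!\cdot\!\Si$. The pencil spanned by $\Si'$ and $\bigcup\Si_i$ has no base points at the nodes. Blowing up its total space inside $\bP_{B'}\times\C$, we obtain a degeneration of $T(B',\Si')$, with trivial monodromy on~$H^2$, to the blowup of $\bP_{B'}$ along~$\bigcup\Si_i$. The latter has one ordinary double point for each node, since the ideal of the center is locally $(x_1,x_2x_3)$. Blowing up $\Si_1,\ldots,\Si_r$ successively, in the proper transforms of~$B'_+$, gives a projective small resolution of it. This resolution is tame by Lemma~\ref{bundle_lmm} and the inductive assumption. By Theorem~\ref{surgery_thm}(1), $T(B',\Si')$ is tame.

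\section{Proofs of Theorems~\ref{cicy_thm} and~\ref{main_thm}}
\label{cicy_sec}

\subsection{Graphs and Determinantal Splittings}

Factors $\bP^0$ are allowed in this subsection, and all equations are general.

\begin{lmm}\label{koszul_lmm}
Let $Z$ be a complete intersection as in Subsection~\ref{bps_subs}, of expected dimension $k\ge2$ and with connected graph. Then $h^p(\cO_Z)=1$ for $p=0,k$ and $h^p(\cO_Z)=0$ otherwise. In particular, $Z$ is a K3 surface if $k=2$.
\end{lmm}

{\it Proof:} The summand of the Koszul resolution indexed by a set $J$ of equations has nonzero cohomology only if $\sum_{j\in J}d_{ij}\in\{0,m_i+1\}$ for every~$i$. By connectedness, $J$ is then empty or consists of all equations. These two summands contribute in the degrees $0$ and~$k$.

We recall the determinantal splitting of \cite{CDLS,GH}; see also~\cite{W}. Let $X$ be a CICY, and write the class of one of its equations as a sum $L_1+\ldots+L_k$ of hyperplane classes. Let $W$ be the smooth fourfold defined by the other equations, and let
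$$A\!:\cO_W^{\oplus k}\longrightarrow\bigoplus_i\cO_W(L_i)$$
be a general homomorphism. The variety $\tilde X=\{Ay=0\}\subset W\times\bP^{k-1}$ is again a CICY. Since the bundles are globally generated, $A$ is transverse to the rank stratification. Thus, $X_0=\{\det A=0\}$ has only ordinary double points, located where $A$ has corank two, and $\tilde X$ is a small resolution of it. A general pencil through $X_0$ is a degeneration of a deformation of~$X$. By Theorem~\ref{surgery_thm}(1), $X$ is tame if $\tilde X$ is.

For a connected graph $\Gamma$ without loops, let
$$X_\Gamma\subset\prod_v\bP^{\textnormal{val}(v)-1}$$
be defined by one bilinear equation for each edge. Its dimension is $b_1(\Gamma)-1$. Splitting all equations of a CICY with graph $\Gamma$ produces~$X_\Gamma$, and so $b_1(\Gamma)=4$. Splitting one of the bilinear equations subdivides the corresponding edge. Choose a spanning tree of~$\Gamma$, and subdivide three of the four remaining edges by new vertices $p_1,p_2,p_3$. We keep the notation $\Gamma$ for the new graph. It is sufficient to show that $X_\Gamma$ is tame.

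Let the fourth edge join the vertices $u$ and~$u'$, and let $W$ be the fourfold defined by all other edges. Let $Y,Y'\subset W$ be cut out by linear forms $h',h$ on the factors of $u',u$, respectively. By Lemma~\ref{koszul_lmm}, $S=Y\cap Y'$ is a K3 surface. If $f$ is the equation of the fourth edge, the family $\{hh'=tf\}\subset W\times\C$ is singular near $t=0$ only along the smooth curve $\Si=S\cap\{f=0\}$. Blowing up $Y'\times0$ resolves it. We obtain a degeneration of $X_\Gamma$ to the union of $Y$ and the blowup of $Y'$ along~$\Si$, glued along~$S$. By Theorem~\ref{surgery_thm} and symmetry, it remains to show that $Y$ is tame.

Root the spanning tree at~$u$, and order its vertices $v_1,\ldots,v_N$ so that children precede their parents. Assign to $v_i$ the edges joining it to its children and to $p_1,p_2,p_3$. If their number is~$k_i$, the factor of $v_i$ in the ambient space of $Y$ is~$\bP^{k_i}$; for $u'$, this takes the linear equation $h'=0$ into account. Let
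$$Y_0=(\bP^1)^3\qquad\hbox{and}\qquad Y_i\subset Y_{i-1}\times\bP^{k_i},$$
where $Y_0$ is the product of the factors of $p_1,p_2,p_3$ and $Y_i$ is defined by the edges assigned to~$v_i$. Then $Y_N=Y$. The equations of $Y_i$ form a general homomorphism from $\cO^{\oplus(k_i+1)}$ to a globally generated bundle of rank $k_i$ on the threefold~$Y_{i-1}$. It has corank one along a smooth, possibly empty, curve and never has corank two. Therefore, $Y_i$ is the blowup of $Y_{i-1}$ along this curve.

By adjunction, $-K_{Y_i}$ is a nonnegative combination of the hyperplane classes. The coefficient of a vertex of the tree is one if its parent has not yet been added, or if it is the root, and is zero otherwise. The coefficient of $p_j$ is two minus the number of its edges used so far. In particular, every connected component of the graph formed by the vertices and edges used so far contains a vertex with a positive coefficient. By Lemma~\ref{koszul_lmm}, a general anticanonical divisor in $Y_i$ is a K3 surface. The bundle $-K_{Y_i}$ is globally generated and has degree one on the exceptional fibers, so this divisor contains none of them. It thus maps isomorphically onto a smooth K3 surface in $Y_{i-1}$ containing the center of the blowup.

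By Theorem~\ref{toric_thm}, $Y_0$ is tame. By Theorem~\ref{surgery_thm}(3), so is each~$Y_i$. This completes the proof of Theorem~\ref{cicy_thm}.

\subsection{From Stable Pairs to BPS Indices}

Let $X$ be a CICY and $y=-q$. By \cite[Corollary 2]{PP2}, the series $\sum_\be\lr1^X_\be v^\be$ equals the exponential of~\eqref{gv_e} under the change of variables $y=e^{\mathfrak iu}$. If $F_\be(y)$ is the coefficient of $v^\be$ in the logarithm of this series, then
$$F_\be(y)=\sum_{r|\be}\frac1rf_{\be/r}(y^r),\qquad\hbox{where}\quad
f_\be(y)=\sum_gn_{g,\be}\big(2-y-y^{-1}\big)^{g-1}.$$
The last sum is finite by~\cite{DIW}, so this is an identity of rational functions, which we expand at~$y=0$. By Theorem~\ref{cicy_thm} and Lemma~\ref{tame_lmm}, the series $F_\be$ form a tame family with the sizes $d=\deg\be$. By M\"obius inversion, $f_\be(y)=\sum_{r|\be}r^{-1}\mu(r)F_{\be/r}(y^r)$. Hence, the series $f_\be$ also form a tame family, and so do
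\begin{equation}\label{poly_e}
\big(2+q+q^{-1}\big)^2f_\be=\sum_gn_{g,\be}\big(2+q+q^{-1}\big)^{g+1}=\sum_m\Om(\be,m)\,q^m.
\end{equation}
Thus, $\Om(\be,m)=0$ for $m<-Cd^2$, and for the remaining $m\le0$
$$|\Om(\be,m)|\le\exp\big(Cd^{3/2}\big)\big(2+Cd^2\big)^{Cd}.$$
Since $\Om(\be,m)=\Om(\be,-m)$, Theorem~\ref{main_thm} follows.

By~\cite{Br}, $\sum_nI_{n,\be}q^n=M(-q)^{\chi(X)}\lr1^X_\be$, where $M$ is the MacMahon function. The $j$th coefficient of the first factor is at most $\exp(cj^{2/3})$ in absolute value, and only $j\le n+Cd^2$ contribute to~$I_{n,\be}$. Corollary~\ref{dt_crl} follows from Theorem~\ref{cicy_thm} and the inequality $dx\le d^{3/2}+x^3$ for $x\ge0$.

\subsection{Proof of Corollary~\ref{quintic_crl}}

Put $x=2+q+q^{-1}$. By~\eqref{cast_e}, the polynomial $p(x)=\sum_gn_{g,d}x^{g+1}$ has degree exactly~$D$. For $m\ge1$, the Chebyshev expansion reads
$$q^m+q^{-m}=\sum_{j=0}^m(-1)^{m-j}\frac{2m}{m+j}\binom{m+j}{2j}x^j.$$
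By~\eqref{poly_e} and Theorem~\ref{main_thm}, with $j=g+1$,
$$|n_{g,d}|\le2D\binom{D+j}{2j}\exp\big(Cd^{3/2}\big).$$
The binomial coefficient is at most $\exp(D\sigma(j/D))$, which gives~\eqref{shape_e}.

Given $\vartheta\in(0,1)$, let
$$r=\frac{1-\vartheta}{1+\vartheta}\qquad\hbox{and}\qquad x_*=\frac{(1-r)^2}r=\frac{4\vartheta^2}{1-\vartheta^2}.$$
Since $\sigma'(s)=\log((1-s^2)/(4s^2))$, the function $\sigma(s)+s\log x_*$ is strictly concave. Its maximum equals $\log(1/r)$ and is attained at $s=\vartheta$.

The polynomial $A(q)=q^Dp(x)$ has a nonzero integer constant term. By Theorem~\ref{main_thm}, the function $Cd^{3/2}-\log|A|$ is nonnegative on the unit disk for some~$C$. It is superharmonic and is at most $Cd^{3/2}$ at the origin, so its integral over the disk is at most $\pi Cd^{3/2}$. For $d$ large, there is therefore a point $q_d$ within $d^{-1/6}$ of $-r$ such that $\log|A(q_d)|\ge-Cd^{11/6}$. The corresponding points $x_d$ converge to~$-x_*$, and
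$$\log|p(x_d)|\ge D\log(1/r)-o(D).$$
Let $n_{g_d,d}\,x_d^{g_d+1}$ be the largest term of~$p(x_d)$. It satisfies the same inequality. By~\eqref{shape_e} and strict concavity, $g_d/D\longrightarrow\vartheta$ and $\log|n_{g_d,d}|=D\sigma(\vartheta)+o(D)$.

Finally, $\sigma$ attains its maximum at $1/\sqrt5$, where its value is $2\log\varphi$. This gives the last claim of the corollary.

\end{document}
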